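# Cubical groups are compact quantum metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rieffel asked when Connes' spectral triple of a group with a length function is a compact quantum metric space. We prove that it is for every proper length function arising from an action on a finite-dimensional CAT(0) cube complex with stabilizers of bounded order. This covers the standard word lengths of all finitely generated Coxeter groups and right-angled Artin groups. We deduce that crossed products of matrix spectral metric spaces by such groups are spectral metric spaces. The stabilizer bound cannot be dropped, and the same example gives an amenable group whose word length does not define a quantum metric.

## 1. Introduction

Let $G$ be a countable group and $\ell$ a proper length function on $G$: it is symmetric, subadditive, zero only at the identity, and has finite balls. Connes [Co] studied the spectral triple $(\mathbb CG,\ell^2G,D_\ell)$, where $D_\ell$ is multiplication by $\ell$. Put $L_\ell(a)=\|[D_\ell,a]\|$, let $\tau$ be the canonical trace, and write $\|a\|_2=\tau(a^*a)^{1/2}$.

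We call $\ell$ **metric** if $(\mathbb CG,L_\ell)$ is a compact quantum metric space, that is, if Connes' distance induces the weak\* topology on the state space of $C_r^*G$. By Rieffel's criterion ([R1], [OR, Proposition 1.3]), this holds if and only if
$$\{a\in\mathbb CG:\ L_\ell(a)\le1,\ \tau(a)=0\}\tag{1.1}$$
is totally bounded in operator norm. The same criterion applies to any spectral triple, with any state in place of $\tau$.

### Previous results

Rieffel [R2] asked which length functions are metric and settled the case of word lengths on $\mathbb Z^d$. The best results since then are the following.

* Word lengths on hyperbolic groups are metric (Ozawa–Rieffel [OR]). Austad [Au] extended this to weakly geodesic hyperbolic lengths.
* Word lengths on groups of polynomial growth are metric, as are all lengths of bounded doubling (Christ–Rieffel [CR]).
* A metric word length remains metric under direct product with a finite, abelian or infinite dihedral group (Austad–Kyed [AK]).
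* No word length on $(\mathbb Z/2)\wr\mathbb F_d$, $d\ge2$, is metric (Klisse [Kl]). Klisse asks whether there is an amenable counterexample.

These results do not decide $\mathbb F_2\times\mathbb F_2$. Among right-angled Coxeter groups, the Ozawa–Rieffel condition holds only in the hyperbolic case [KP]. Rapid decay gives quantum metrics if one replaces $L_\ell$ by a higher-order commutator seminorm [AC], but that is not Connes' metric.

### New results

Let $G$ act by automorphisms on a CAT(0) cube complex $X$ of dimension at most $n$, where $1\le n<\infty$. Assume that all vertex stabilizers have order at most $N<\infty$. Let $d$ be the edge-path metric and $o$ a vertex. We do not assume cocompactness or local finiteness.

Call $\ell$ **cubical** if $\ell(g)-\kappa\, d(o,go)$ is bounded for some such action and some $\kappa>0$.

**Theorem A.** *Every proper cubical length function is metric.*

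**Corollary.** *The following length functions are metric.*

1. *The standard word length of any finitely generated Coxeter group.*
2. *The standard word length of any finitely generated right-angled Artin group, for example of a finite product of free groups.*
3. *The length $\ell(g)=\max(1,d(o,go))$, $g\ne e$, for any proper cocompact action on a CAT(0) cube complex.*

For (1), a Coxeter group acts properly on a finite-dimensional CAT(0) cube complex with an orbit map that is isometric for the standard word metric [NR]. Its finite subgroups have bounded order because it is virtually torsion-free. For (2), the Cayley graph is the 1-skeleton of the universal cover of the Salvetti complex. Item (3) is immediate.

Theorem A follows from a quantitative inequality. Let $D$ be multiplication by $d(o,go)$, and let $L(a)=\|[D,a]\|$.

**Theorem B.** *There is a constant $C_n$ such that every self-adjoint $a\in\mathbb CG$ satisfies*
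$$\|e^a\|\le C_n\,N\,(1+L(a))^{3n}\,\tau(e^a).$$

Austad, Kaad and Kyed [AKK] proved that crossed products by *amenable* groups with metric lengths are spectral metric spaces. We remove amenability when the base is a matrix spectral metric space in Kaad's sense [Ka]. For trivial actions, compare [AK].

**Theorem C.** *Let $\ell$ be a metric length function on a countable group $G$, for example a proper cubical one. Let $(\mathcal A,\mathcal H,D_{\mathcal A})$ be a matrix spectral metric space. Let $\alpha$ be an action of $G$ on the norm closure $A$ of $\mathcal A$ that preserves $\mathcal A$ and satisfies $\sup_g\|[D_{\mathcal A},\alpha_g(x)]\|<\infty$ for all $x\in\mathcal A$. Then the tensor-sum spectral triple of [AKK] on $A\rtimes_rG$ is a spectral metric space.*

Our last result answers Klisse's question on amenable groups. It also shows that the stabilizer bound in Theorem A is needed.

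**Theorem D.** *The lamplighter group $(\mathbb Z/2)\wr\mathbb Z$ has a word length that is not metric. It also acts on a product of two trees with finite vertex stabilizers so that $d(o,go)$ is a proper length function that is not metric.*

We do not settle the question for arbitrary generating sets of the groups in the Corollary.

### Method

For a given $a$ we construct a $G$-invariant Parseval frame of $\ell^2G$ whose vectors are labelled by vertices of $X$. In this frame, half of the squared $L^2$-norm of $e^a$ lies within distance $O(1+L(a))$ of the diagonal, however large the support of $a$ is. Rapid decay can then be applied at that scale.

Section 3 contains the estimate through which $L(a)$ enters. Section 4 uses it to deform the half-space projections into operators that almost commute with $a$ and with each other. Sections 5 and 6 produce the frame by a flow that splits vectors and moves their labels.

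The proof borrows several ideas: the median argument for rapid decay [ChR], the construction of Wannier functions by minimizing their spread [MV], Lindblad's form of quantum Markov evolutions, Bochner's identity, and the arguments of Nash and Moser. The versions we need are proved below.

## 2. Kernels over a cube complex

In Sections 2–7, $C$ and $c$ denote positive constants depending only on $n$. Constants $K,K_s$ may also depend on $N$, $s$ and the element $a$ under study. No constant depends on the sets $\Omega$ introduced below.

### Geometry

We identify $X$ with its vertex set. Passing to the convex hull of $Go$, we may assume that it is countable. We use the following standard facts [Sa, Che].

* **(X1)** Each wall (hyperplane) divides $X$ into two half-spaces $h,h^c$, and $d(x,y)$ is the number of walls separating $x$ and $y$.
* **(X2)** Any three vertices have a median, which lies in the interval $I(x,y)=\{m:d(x,m)+d(m,y)=d(x,y)\}$ between any two of them.
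* **(X3)** Two half-spaces containing $y$ but not $x$ are nested or have crossing walls. At most $n$ walls cross pairwise.
* **(X4)** Each half-space $h$ has a 1-Lipschitz nearest-point map $p_h:X\to h$. The walls separating $x$ from $p_h(x)$ are exactly those separating $x$ from $h$.

By (X3) and Dilworth's theorem, the half-spaces containing $y$ but not $x$ split into $n$ chains. A vertex of $I(x,y)$ is determined by how many members of each chain contain it. Hence
$$\#\{m\in I(x,y):d(x,m)\le r\}\le(1+r)^n.\tag{2.1}$$

### Kernels

A *based set* is a countable free $G$-set $\Omega$ with an equivariant map $\pi:\Omega\to X$. We suppress $\pi$ in expressions such as $d(\omega,\omega')$ and $\omega\in h$. The group $G$ is based by $g\mapsto go$.

A *kernel* is a $G$-invariant matrix $x$ indexed by a product of two based sets. We use the following notation.

* $|x|$ is the **entrywise** absolute value of $x$, and $\|x\|$ is its operator norm.
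* $(\Lambda x)(\omega,\omega')=d(\omega,\omega')x(\omega,\omega')$.
* $\|x\|_2^2$ is the sum of $|x(\omega,\omega')|^2$ over orbits of pairs.
* $\tau(x)$ is the sum of the diagonal entries over orbits.
* $\|x\|_{(s)}=\|(1+\Lambda)^sx\|_2$. The kernel is *smooth* if all these norms are finite.

Summing over orbit representatives of columns or of rows gives $\|xy\|_2\le\|x\|\|y\|_2$ and $\|xy\|_2\le\|x\|_2\|y\|$.

We identify $a\in\mathbb CG$ with the kernel $a(g^{-1}g')$ on $G\times G$. This is the left regular representation conjugated by inversion. Since inversion commutes with $D$, it does not change $L(a)$.

**Lemma 2.1.** *If $x$ vanishes where $d>r$, then $\||x|\|\le\sqrt N(1+r)^{3n/2}\|x\|_2$.*

*Proof.* Let $\xi,\zeta$ be nonnegative $\ell^2$-vectors. For $m\in X$, let $x_m$ be the restriction of $|x|$ to pairs with $m\in I(\omega,\omega')$. Let $\xi_m,\zeta_m$ be the restrictions of $\xi,\zeta$ to those $\omega$ with $m\in I(\omega,o)$ and $d(\omega,m)\le r$. Grouping pairs by the median of $o,\omega,\omega'$ gives
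$$\langle\xi,|x|\zeta\rangle\le\sum_m\|x_m\|_{\rm HS}\|\xi_m\|\|\zeta_m\|.$$
By (2.1), each orbit of pairs contributes at most $N(1+r)^n$ entries to $x_m$. So $\|x_m\|_{\rm HS}^2\le N(1+r)^n\|x\|_2^2$. Also by (2.1), $\sum_m\|\xi_m\|^2\le(1+r)^n\|\xi\|^2$, and likewise for $\zeta$. Apply Cauchy–Schwarz. ∎

Put $s_0=3n/2+1$. Decomposing into spheres, and then using the triangle inequality for $d$, we obtain
$$\||x|\|\le K\|x\|_{(s_0)},\qquad
\big\||x_1|\cdots|x_p|\big\|_{(s)}\le p^s\sum_i\|x_i\|_{(s)}\prod_{j\ne i}\||x_j|\|.\tag{2.2}$$
Thus smooth kernels are bounded operators. They are closed under products, adjoints, $|\cdot|$ and $\Lambda$.

If $a=a^*\in\mathbb CG$ and $f\in C_c^\infty(\mathbb R)$, then
$$f(a)\text{ is smooth},\qquad L(f(a))\le C_f\,L(a),\tag{2.3}$$
where $C_f$ depends only on $f$. Indeed, Duhamel's formula gives $L(e^{ita})\le|t|L(a)$. It also bounds the $p$-fold commutator of $e^{ita}$ with $D$ by $K_p(1+|t|)^p$. Now integrate against the Fourier transform of $f$, and apply the commutators to $\delta_e$.

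### Families

A *family* $(x_h)$ or $(x_{hk})$ is a $G$-equivariant collection of matrices indexed by half-spaces, which changes sign when an index is replaced by its complement. The symbol $\sum_h$ denotes **one half** of the sum over all half-spaces. When the summand is unchanged by $h\mapsto h^c$, this is a sum over walls, each oriented as we please.

A family is *smooth* if $\sum|x_h|$, respectively $\sum|x_{hk}|$, is smooth. Put $\langle x,y\rangle=\tau(\sum x_h^*y_h)$ and $\|x\|_2^2=\langle x,x\rangle$, and similarly for two indices.

The trace of a summed product of smooth families is, by (2.2), an absolutely convergent sum over $G$-orbits of configurations. We may therefore rearrange such sums and permute the factors cyclically.

For one-index families define
$$\|x\|_{\rm r}=\Big\|\sum_hx_hx_h^*\Big\|_2^{1/2},\qquad
\|x\|_{\rm c}=\Big\|\sum_hx_h^*x_h\Big\|_2^{1/2},\qquad
\|x\|_4=\max(\|x\|_{\rm r},\|x\|_{\rm c}).$$
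These are the row and column $L^4$-norms. They do not increase when $x$ is multiplied on either side by a contractive kernel. Cyclicity and Cauchy–Schwarz give
$$\begin{gathered}
\|(x_hx_k^*)\|_2=\|x\|_{\rm c}^2,\qquad \|(x_h^*x_k)\|_2=\|x\|_{\rm r}^2,\\
\|(x_hy_k)\|_2\le\|x\|_{\rm c}\|y\|_{\rm r},\qquad \Big\|\sum_hx_hy_h\Big\|_2\le\|x\|_{\rm r}\|y\|_{\rm c}.
\end{gathered}\tag{2.4}$$
For the last inequality, expand the square as $\tau(\sum_{h,k}x_k^*x_h\,y_hy_k^*)$ and use the first line.

## 3. The basic estimate

On any $\ell^2\Omega$, let $Q_h$ be the projection onto $\ell^2(\pi^{-1}h)$. Put $\partial_hx=Q_hx-xQ_h$. By (X1),
$$\sum_h|\partial_hx|=\Lambda|x|,\qquad\sum_h\partial_h^2=\Lambda .$$

**Lemma 3.1.** *Let $y=y^*$ and $0\le u\le1$ be smooth kernels on $G\times G$. Then*
$$\|u\,\partial y\|_{\rm c}^2=\|(\partial y)u\|_{\rm r}^2\le L(y)\|y\|\,\|u\|_2,\qquad
\|u(\partial y)u\|_2^2\le L(y)\|y\|\,\|u\|_2^2 .$$

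*Proof.* For smooth $x$ put $\Phi(x)=\sum_h(\partial_hy)^*x\,\partial_hy$. For four vertices $v_1,\dots,v_4$ with mutual distances $d_{ij}$, (X1) gives
$$2\sum_h\big(1_h(v_2)-1_h(v_1)\big)\big(1_h(v_3)-1_h(v_4)\big)=d_{13}+d_{24}-d_{23}-d_{14}.$$
Therefore
$$2\Phi(x)=\Lambda(yx)y+y\Lambda(xy)-y\Lambda(x)y-\Lambda(yxy)=R(x)y-R(xy),$$
where $R(x)=\Lambda(yx)-y\Lambda(x)$. Since $R(x)\delta_e=[D,y]x\delta_e$, we have $\|R(x)\|_2\le L(y)\|x\|_2$. It follows that
$$\|\Phi(x)\|_2\le L(y)\|y\|\|x\|_2.$$
The quantities to be estimated are $\|\Phi(u^2)\|_2$ and $\tau(u^2\Phi(u^2))$. ∎

## 4. Half-space operators adapted to $a$

Fix $a=a^*\in\mathbb CG$ and put
$$W=1+L(a),\qquad\psi=e^a,\qquad\mu=\|\psi\|_2 .$$
Fix once and for all smooth functions $\chi,\upsilon:\mathbb R\to[0,1]$ with the following properties: $\chi$ is supported in $[-1,1]$ and $\sum_{j\in\mathbb Z}\chi(t-j)^2=1$, while $\upsilon$ is supported in $[-4,4]$ and equals $1$ on $[-3,3]$. Set
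$$z_j=\chi(a-j),\qquad u_j=\upsilon(a-j),\qquad\mu_j=\|u_j\|_2 .$$
Only finitely many of these are nonzero. Up to universal constants,
$$\psi^2\asymp\sum_je^{2j}z_j^2\asymp\sum_je^{2j}u_j^2,\qquad\mu^2\asymp\sum_je^{2j}\mu_j^2.\tag{4.1}$$

Define the unital completely positive map $\Theta(x)=\sum_jz_jxz_j$, and put
$$q_h=\Theta(Q_h),\qquad F_{hk}=\Theta(Q_hQ_k)-q_hq_k,\qquad\sigma_h=\psi^{-1}[q_h,\psi^2].$$
Then $0\le q_h\le1$, $q_{h^c}=1-q_h$, and $[q_k,q_h]=F_{hk}-F_{kh}$. Moreover $q_h=Q_h+A_h$, where
$$A_h=\sum_jz_j\,\partial_hz_j$$
is a smooth family.

Suppose $x$ is a product of functions of $a$ and at most two operators in the range of $\Theta$. Since $z_iz_j=0$ for $|i-j|\ge2$, we have
$$z_jx=z_jxu_j.\tag{4.2}$$

**Lemma 4.1.** *The families $F$ and $\sigma$ are smooth, and:*

1. $\|z_jF\|_2\le CW\mu_j$, *and hence* $\|\psi F\|_2\le CW\mu$;
2. $\|z_j\sigma\|_4^2\le Ce^{2j}W\mu_j$;
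3. $\|([q_h,\psi])\|_2^2\le CW\mu^2$.

*Proof.* (1) Let $V$ be the column isometry with entries $z_i$, and let $\Pi=1-VV^*$. Then $F_{hk}=V^*Q_h\Pi Q_kV$. Since $\Pi V=0$, for $u=1$ or $u=u_j$ we have
$$uF_{hk}u=\big(\partial_h(Vu)\big)^*\,\Pi\,\partial_k(Vu).$$
The case $u=1$ shows that $F$ is smooth.

The column $Vu_j$ has at most nine nonzero entries, and $z_jF=z_j(u_jFu_j)u_j$ by (4.2). So $z_jF_{hk}$ is a sum of at most $81$ terms of the form
$$z_j(\partial_hy)^*\,v\,(\partial_ky')u_j.$$
Here $y,y',v$ are self-adjoint contractive functions of $a$, and $L(y),L(y')\le CW$ by (2.3). By (2.4) and Lemma 3.1, each term has $L^2$-norm at most
$$\|z_j\partial y\|_{\rm c}\,\|(\partial y')u_j\|_{\rm r}\le CW\mu_j.$$
The bound on $\psi F$ follows from (4.1).

(2) and (3). For a function $y$ of $a$ we have $[q_h,y]=\Theta(\partial_hy)$. In particular $\sigma$ is smooth. For $p=1,2$, (4.2) gives
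$$z_j[q_h,\psi^p]=z_j[q_h,\psi^pu_j]=\sum_{|i-j|\le1}z_j\,z_i\,\partial_h(\psi^pu_j)\,z_i.$$
By (2.3), $y=\psi^pu_j$ satisfies $L(y)\|y\|\le Ce^{2pj}W$. Also $\|z_i\|_2\le\mu_j$ for $|i-j|\le1$, and $\|z_j\psi^{-1}\|\le e^{1-j}$. Lemma 3.1 now gives (2). It also gives $\|(z_j[q_h,\psi])\|_2^2\le Ce^{2j}W\mu_j^2$, and summing over $j$ proves (3). ∎

## 5. A flow on frames

A *frame* is a smooth kernel $\eta$ on $G\times\Omega$, for some based set $\Omega$. It is *Parseval* if $\eta\eta^*=1$. We regard the column $\eta_\omega\in\ell^2G$ as a vector labelled by the vertex $\pi\omega$. Define
$$\nabla_h\eta=q_h\eta-\eta Q_h=\partial_h\eta+A_h\eta,\qquad\Delta=\sum_h\nabla_h^2,\qquad
\mathcal E(\eta)=\|\psi\nabla\eta\|_2^2 .$$
On the column $\omega$, the operator $\nabla_h$ acts as the self-adjoint operator $q_h-1_h(\omega)$. Applying $\nabla$ preserves smoothness.

Writing $\operatorname{Re}x=(x+x^*)/2$, and applying the identity $[q_h,\xi\zeta^*]=(\nabla_h\xi)\zeta^*-\xi(\nabla_h\zeta)^*$ twice, we get
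$$[q_k,[q_h,\eta\eta^*]]=2\operatorname{Re}\big((\nabla_k\nabla_h\eta)\eta^*\big)-\nabla_h\eta(\nabla_k\eta)^*-\nabla_k\eta(\nabla_h\eta)^*.\tag{5.1}$$

This section and the next prove the following.

**Proposition 5.1.** *There is a Parseval frame with $\mathcal E(\eta)\le CW\mu^2$.*

The *split frame* $\eta^\sharp$ is defined by
$$\Omega^\sharp=\{(\omega,h):\omega\notin h\},\qquad\pi(\omega,h)=p_h(\pi\omega),\qquad\eta^\sharp_{(\omega,h)}=q_h\eta_\omega .$$
So we cut each vector by each half-space that misses its label, and move the label into that half-space. Note that $\eta^\sharp\eta^{\sharp*}=\sum_h\nabla_h\eta(\nabla_h\eta)^*$.

**Lemma 5.2.** *Let $B=\Delta-\Lambda$. For $s\ge s_0$,*
$$\|B\eta\|_{(s)}\le K_s\|\eta\|_{(s)},\qquad
\|\eta^\sharp\|_{(s)}^2\le\|\Lambda^{1/2}\eta\|_{(s)}^2+K_s\|\eta\|_{(s)}^2 .$$

*Proof.* Put $\alpha_s(g,g')=2\sum_h(1+d(g,h))^s|A_h(g,g')|$. A term $z_j(g,g'')\,\partial_hz_j(g'',g')$ of $A_h(g,g')$ vanishes unless $h$ separates $g''$ from $g'$. In that case $d(g,h)\le d(g,g'')+d(g'',g')$. Hence $\alpha_s$ is smooth.

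Expanding $(\partial_h+A_h)^2$ gives $|B\eta|\le(2\alpha_0+\alpha_0^2)|\eta|$. The first bound follows from (2.2).

The entry of $\eta^\sharp$ at $(g,(\omega,h))$ is $1_h(g)\eta(g,\omega)+(A_h\eta)(g,\omega)$. By (X4), $d(g,p_h\omega)\le d(g,h)+d(g,\omega)$. Write $\rho=d(g,\omega)$, $b=|\eta(g,\omega)|$ and $b'=(\alpha_s|\eta|)(g,\omega)$. Exactly $\rho$ half-spaces contain $g$ and miss $\omega$. So the pair $(g,\omega)$ contributes at most
$$(1+\rho)^{2s}(\rho b^2+2bb'+b'^2)$$
to $\|\eta^\sharp\|_{(s)}^2$. Sum over orbits and use (2.2). ∎

Define the quadratic forms
$$J(\eta)=\operatorname{Re}\langle\psi\nabla\Delta\eta,\psi\nabla\eta\rangle,\qquad
\dot{\mathcal E}(\eta)=\mathcal E(\eta^\sharp)-J(\eta).$$
The form $\dot{\mathcal E}$ is the derivative of $\mathcal E$ at $t=0$ along $(\eta-\frac t2\Delta\eta)\oplus\sqrt t\,\eta^\sharp$. Here $\oplus$ denotes the union of two sets of columns.

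**Lemma 5.3.** *The supremum of $\dot{\mathcal E}$ over all Parseval frames is nonnegative.*

*Proof.* Call the supremum $\gamma$, and assume it is finite. Fix $T>0$, and let $t=T/p\le1$ with $p$ an integer. For a frame $\eta$ put
$$\tilde\eta=(1+t\Lambda)^{-1/2}\eta,\qquad
\mathcal T\eta=\big(\tilde\eta-\tfrac t2B\eta\big)\oplus\sqrt t\,\tilde\eta^\sharp .$$
We have $\|\tilde\eta\|_{(s)}^2+t\|\Lambda^{1/2}\tilde\eta\|_{(s)}^2=\|\eta\|_{(s)}^2$. So Lemma 5.2 gives
$$\|\mathcal T\eta\|_{(s)}^2\le(1+K_st)\|\eta\|_{(s)}^2\qquad(s\ge s_0).$$
Let $\eta^{(0)}$ be the identity kernel on $G\times G$, and let $\eta^{(i+1)}=\mathcal T\eta^{(i)}$. Every norm $\|\eta^{(i)}\|_{(s)}$ is then bounded uniformly in $p$ and $i\le p$. All error terms below are uniform in $i\le p$, and for kernels they hold in every norm $\|\cdot\|_{(s)}$.

For $\eta=\eta^{(i)}$, Taylor's formula gives
$$\tilde\eta-\tfrac t2B\eta=\eta-\tfrac t2\Delta\eta+O(t^2),\qquad\tilde\eta^\sharp=\eta^\sharp+O(t).$$
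Put $S_i=\eta^{(i)}\eta^{(i)*}$. Using (5.1) with $k=h$, we get
$$\mathcal E(\eta^{(i+1)})=\mathcal E(\eta^{(i)})+t\,\dot{\mathcal E}(\eta^{(i)})+O(t^2),\tag{5.2}$$
$$S_{i+1}=S_i-\frac t2\sum_h[q_h,[q_h,S_i]]+O(t^2).$$

For smooth $x$ we have $\langle x,\sum_h[q_h,[q_h,x]]\rangle=\|([q_h,x])\|_2^2\ge0$. Taking $x=S_i-1$ yields
$$\|S_{i+1}-1\|_2^2\le\|S_i-1\|_2^2+O(t^2).$$
Since $S_0=1$, it follows that $\|S_i-1\|_2^2=O(t)$. The inequality $\|x\|_{(s)}^2\le\|x\|_2\|x\|_{(2s)}$ then shows that $S_i-1=o(1)$ in every norm as $p\to\infty$.

By (2.2), once $\||S_i-1|\|<1/2$ the binomial series for $S_i^{-1/2}$ converges in every norm, and $S_i^{-1/2}=1+o(1)$. Thus $S_i^{-1/2}\eta^{(i)}$ is a Parseval frame equal to $\eta^{(i)}+o(1)$. The form $\dot{\mathcal E}$ is bounded with respect to some $\|\cdot\|_{(s)}$, independently of $\Omega$. Hence $\dot{\mathcal E}(\eta^{(i)})\le\gamma+o(1)$.

Sum (5.2) over $i<p$ and let $p\to\infty$. Since $\mathcal E\ge0$, we obtain $0\le\mathcal E(\eta^{(0)})+T\gamma$. As $T$ is arbitrary, $\gamma\ge0$. ∎

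## 6. The flow decreases large energy

**Lemma 6.1.** *Every Parseval frame satisfies*
$$\dot{\mathcal E}(\eta)\le-c\,\mathcal E(\eta)^2/\mu^2+CW^2\mu^2 .$$

Proposition 5.1 follows at once, since Lemma 5.3 provides a Parseval frame with $\dot{\mathcal E}(\eta)\ge-W^2\mu^2$.

*Proof.* Note that $\|\eta\|=1$. Put
$$P=\|(\psi\nabla_k\nabla_h\eta)\|_2,\qquad Y=\|\psi\Delta\eta\|_2,\qquad M=P+Y,\qquad w=W\mu .$$
We show that $J(\eta)$ is close to $P^2$, while $\mathcal E(\eta^\sharp)$ is smaller than $P^2$ by a definite proportion, up to errors.

**Step 1: an $L^4$ bound for $\nabla\eta$.** The left side of (5.1) vanishes. For $v_h=u_j\nabla_h\eta$ this gives
$$v_hv_k^*+v_kv_h^*=2\operatorname{Re}\big(u_j(\nabla_k\nabla_h\eta)\eta^*u_j\big).\tag{6.1}$$
Setting $k=h$ and summing gives $\|v\|_{\rm r}^2\le\|u_j\Delta\eta\|_2$.

By (2.4), the squared $L^2$-norm of the left side of (6.1), as a two-index family, is
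$$2\|v\|_{\rm c}^4+2\operatorname{Re}\tau\Big(\sum_{h,k}(v_k^*v_h)^2\Big)\ \ge\ 2\|v\|_{\rm c}^4-2\|v\|_{\rm r}^4 .$$
Consequently
$$\|u_j\nabla\eta\|_4^4\le\|u_j\Delta\eta\|_2^2+2\|(u_j\nabla_k\nabla_h\eta)\|_2^2 .$$
By (4.1), $\sum_je^{2j}\|u_j\nabla\eta\|_4^4\le CM^2$. Cauchy–Schwarz then gives
$$\sum_je^{2j}W\mu_j\,\|u_j\nabla\eta\|_4^2\le CwM.\tag{6.2}$$
The case $k=h$ of (5.1) also gives
$$\mathcal E(\eta)=\operatorname{Re}\tau\big(\psi(\Delta\eta)\eta^*\psi\big)\le\mu M.\tag{6.3}$$

**Step 2: a Bochner formula.** We have the commutation rules
$$[\nabla_k,\nabla_h]=[q_k,q_h],\qquad\nabla_h\psi^2=\psi^2\nabla_h+\psi\sigma_h.$$
Start from $J(\eta)=\operatorname{Re}\sum_{h,k}\langle\nabla_k\nabla_h\nabla_h\eta,\psi^2\nabla_k\eta\rangle$, with inner products computed column by column. Moving $\nabla_k$ to the right gives
$$J(\eta)=Y^2+\operatorname{Re}\Big\langle\psi\Delta\eta,\sum_k\sigma_k\nabla_k\eta\Big\rangle.$$
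If instead we commute $\nabla_k$ past one $\nabla_h$ and move that $\nabla_h$ to the right, we get
$$J(\eta)=P^2+\operatorname{Re}\sum_{h,k}\big\langle\psi\nabla_k\nabla_h\eta,\ \psi[q_h,q_k]\eta+\sigma_h\nabla_k\eta\big\rangle+\operatorname{Re}Z,$$
where
$$Z=\tau\Big(\sum_{h,k}(\nabla_k\eta)^*\psi^2[q_k,q_h]\nabla_h\eta\Big).$$

We estimate the error terms. Lemma 4.1(1) gives $\|(\psi[q_h,q_k]\eta)\|_2\le Cw$.

Next, $\sum_jz_j^2=1$, and $z_j\sigma_h=z_j\sigma_hu_j$ by (4.2). So (2.4), Lemma 4.1(2) and (6.2) give
$$\|(\sigma_h\nabla_k\eta)\|_2^2+\Big\|\sum_k\sigma_k\nabla_k\eta\Big\|_2^2
\le2\sum_j\|z_j\sigma\|_4^2\,\|u_j\nabla\eta\|_4^2\le CwM .$$

Finally, by (4.2) and cyclicity,
$$Z=\sum_j\tau\Big(\sum_{h,k}z_j^2\psi^2[q_k,q_h]\,(u_j\nabla_h\eta)(u_j\nabla_k\eta)^*\Big).$$
Thus (2.4), Lemma 4.1(1) and (6.2) give
$$|Z|\le C\sum_je^{2j}W\mu_j\|u_j\nabla\eta\|_{\rm c}^2\le CwM.$$

Combining these estimates and using Young's inequality, we have for every $\varepsilon>0$
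$$|J(\eta)-P^2|+|J(\eta)-Y^2|\le C(wM+w^{1/2}M^{3/2})\le\varepsilon M^2+C_\varepsilon w^2.\tag{6.4}$$
Since $M^2\le2P^2+2Y^2$, the case $\varepsilon=1/4$ yields
$$M^2\le8P^2+Cw^2.\tag{6.5}$$

**Step 3: the gain from moving labels.** In this step $\sum'$ runs over orbit representatives $\omega\in\Omega$ and over the indicated half-spaces not containing $\omega$. This counts each wall once, so
$$P^2={\sum_{\omega,h,k}}'\|\psi q_kq_h\eta_\omega\|^2 .$$
Put
$$\Gamma={\sum_{\omega,h}}'d(\omega,h)\,\|\psi q_h\eta_\omega\|^2 .$$

By (X4), the new label $p_h(\omega)$ lies in $k$ exactly when $h\subseteq k$, and there are $d(\omega,h)$ such $k$. Hence $\mathcal E(\eta^\sharp)$ is obtained from $P^2$ by replacing $q_k$ with $q_k-1$ in the terms with $h\subseteq k$. In these terms $Q_kQ_h=Q_h$, so
$$q_kq_h=q_h-F_{kh},\qquad(q_k-1)q_h=-F_{kh}.$$
Apply the inequality $\|f\|^2-\|x-f\|^2\le2\|f\|^2-\frac12\|x\|^2$ with $x=\psi q_h\eta_\omega$ and $f=\psi F_{kh}\eta_\omega$. With Lemma 4.1(1) this gives
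$$\mathcal E(\eta^\sharp)\le P^2-\tfrac12\Gamma+Cw^2.\tag{6.6}$$

It remains to compare $\Gamma$ with $P^2$. Fix $\omega$ and an integer $r\ge1$. Let $\mathcal K$ be the set of half-spaces $k$ with $1\le d(\omega,k)\le r$.

By (X4), distinct nested members of $\mathcal K$ have different distances from $\omega$. By (X3), each vertex therefore lies in at most $nr$ members of $\mathcal K$. Thus, with ordinary sums over $\mathcal K$,
$$\sum_{k\in\mathcal K}q_k^2\le\Theta\Big(\sum_{k\in\mathcal K}Q_k\Big)\le nr.$$
By (4.1) and (4.2), every $\zeta\in\ell^2G$ satisfies
$$\sum_{k\in\mathcal K}\|\psi q_k\zeta\|^2\le C\sum_je^{2j}\sum_{k\in\mathcal K}\|q_ku_j\zeta\|^2\le Cr\|\psi\zeta\|^2 .$$

Take $\zeta=q_h\eta_\omega$ and $r=d(\omega,h)$. We find that the terms of $P^2$ with $d(\omega,k)\le d(\omega,h)$ sum to at most $C\Gamma$. In the remaining terms, write $q_kq_h=q_hq_k+[q_k,q_h]$ and use Lemma 4.1(1). This gives $P^2\le C\Gamma+Cw^2$. By (6.6),
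$$\mathcal E(\eta^\sharp)\le(1-c)P^2+Cw^2.\tag{6.7}$$

**Conclusion.** By (6.4) and (6.7),
$$\dot{\mathcal E}(\eta)\le-cP^2+\varepsilon M^2+C_\varepsilon w^2.$$
For $\varepsilon$ small in terms of $n$, (6.5) turns this into $\dot{\mathcal E}(\eta)\le-cM^2+Cw^2$. Now apply (6.3). ∎

## 7. Proofs of Theorems A and B

*Proof of Theorem B.* Take $\eta$ from Proposition 5.1 and let $x=\eta^*\psi\eta$, a kernel on $\Omega\times\Omega$. Since $\eta\eta^*=1$, we have $\|x\|_2=\mu$. Also
$$\partial_hx=\eta^*\psi\nabla_h\eta-(\nabla_h\eta)^*\psi\eta+\eta^*[q_h,\psi]\eta .$$
Proposition 5.1 and Lemma 4.1(3) therefore give a constant $C_0=C_0(n)$ with
$$\|\Lambda^{1/2}x\|_2^2=\|\partial x\|_2^2\le C_0W\mu^2 .$$

Let $x_0$ be the restriction of $x$ to pairs at distance at most $r=2C_0W$. By Markov's inequality, $\|x_0\|_2^2\ge\mu^2/2$. On the other hand, positivity of $\psi$ and Lemma 2.1 give
$$\|x_0\|_2^2=\tau(xx_0)=\tau(\psi\,\eta x_0\eta^*)\le\|x_0\|\,\tau(\psi)\le\sqrt N(1+r)^{3n/2}\|x_0\|_2\,\tau(\psi).$$
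We have proved, for every self-adjoint $a\in\mathbb CG$, that
$$\tau(e^{2a})\le CN(1+L(a))^{3n}\,\tau(e^a)^2.\tag{7.1}$$

Put $f_i=2^{-i}\log\tau(e^{2^ia})$. Applying (7.1) to $2^ia$ gives
$$f_{i+1}\le f_i+2^{-i-1}\Big(\log\big(CN(1+L(a))^{3n}\big)+3ni\log2\Big).$$
Since $\tau$ is faithful, $f_i\to\log\|e^a\|$. Summing over $i\ge0$ proves the theorem. ∎

*Proof of Theorem A.* Let $b=b^*\in\mathbb CG$ satisfy $\|b\|=1$ and $L_\ell(b)\le\lambda$. Since $D_\ell-\kappa D$ is bounded, $L(b)\le\lambda'$ for some $\lambda'$ independent of $b$.

Replacing $b$ by $-b$ if necessary, assume that $1$ is in the spectrum of $b$. For $\beta>0$ we have $e^{\beta t}\le e^{\beta/2}+4e^\beta t^2$ on $[-1,1]$. So Theorem B, applied to $\beta b$, gives
$$1\le C_nN(1+\beta\lambda')^{3n}\big(e^{-\beta/2}+4\|b\|_2^2\big).$$
Choosing $\beta$ large shows that $\|b\|_2\ge\delta(\lambda)>0$.

By homogeneity, and by taking real and imaginary parts, for every $\varepsilon>0$ there is $K_\varepsilon$ with
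$$\|b\|\le\varepsilon L_\ell(b)+K_\varepsilon\|b\|_2\qquad\text{for all }b\in\mathbb CG.\tag{7.2}$$

An element $b$ of the set (1.1) satisfies $b(e)=0$ and
$$\sum_g\ell(g)^2|b(g)|^2=\|[D_\ell,b]\delta_e\|^2\le1.$$
Since $\ell$ is proper, that set is totally bounded for $\|\cdot\|_2$. Applying (7.2) to differences shows that it is totally bounded in operator norm. ∎

## 8. Crossed products

We use two properties of a matrix spectral metric space [Ka]. First, it is a spectral metric space. Second, for every $\varepsilon>0$ there are a complete isometry $\iota$ and a bounded finite-rank map $\Psi$, both from $\mathcal A$ to some operator system, whose entrywise extensions satisfy
$$\|\iota(x)-\Psi(x)\|\le\varepsilon\|[1\otimes D_{\mathcal A},x]\|\qquad(x\in M_p(\mathcal A),\ p\ge1).\tag{8.1}$$

*Proof of Theorem C.* In this proof $\mathbb CG$ acts by the left regular representation $\lambda$. An element $z=\sum_gz_g\lambda_g$ of $\mathcal A\rtimes_{\rm alg}G$ acts on $\ell^2(G,\mathcal H)$ by the matrix $z(s,t)=\alpha_s^{-1}(z_{st^{-1}})$. The seminorm of the tensor sum dominates both $\|[D_\ell\otimes1,z]\|$ and $\|[1\otimes D_{\mathcal A},z]\|$; see [AKK, §5.2].

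Fix a state $\phi_0$ of $A$. Let $\mathcal B$ be the set of $z$ for which both commutators have norm at most $1$ and $\phi_0(z_e)=0$. It suffices to show that $\mathcal B$ is totally bounded.

For $\phi\in A^*$, let $z^\phi$ be the scalar matrix $(\phi(z(s,t)))$. For $z\in\mathcal B$ we have $\|[D_\ell,z^\phi]\|\le\|\phi\|$.

**Claim.** *For each $\phi\in A^*$, the set $\{z^\phi:z\in\mathcal B\}$ is totally bounded.*

Suppose first that the $G$-orbit of $\phi$ spans a finite-dimensional space. The action on this space is bounded, hence unitarizable. So the space has a basis $(\phi_i)$ with
$$\phi_i\circ\alpha_s^{-1}=\sum_jU_{ij}(s)\phi_j,\qquad U(s)\text{ unitary}.$$
Put $b_j=\sum_g\phi_j(z_g)\lambda_g\in\mathbb CG$, and regard the $U_{ij}$ as diagonal operators on $\ell^2G$. Then
$$z^{\phi_i}=\sum_jU_{ij}b_j,\qquad b_j=\sum_i\overline{U_{ij}}\,z^{\phi_i}.$$
The second formula bounds $L_\ell(b_j)$ uniformly on $\mathcal B$. The numbers $\tau(b_j)=\phi_j(z_e)$ are also bounded, because $\|[D_{\mathcal A},z_e]\|\le1$ and $\phi_0(z_e)=0$. Since $\ell$ is metric, the $b_j$ range over totally bounded sets. The first formula now proves the claim for such $\phi$.

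The orbit of each $x\in\mathcal A$ is bounded in norm and in Lipschitz seminorm, so it is precompact. Hence $\alpha(G)$ has compact closure in $\operatorname{Aut}(A)$. By the Peter–Weyl theorem, the states whose orbits span finite-dimensional spaces are weak\* dense in the state space. They are therefore dense for the Connes distance $\rho$.

For finitely supported unit vectors $\xi,\zeta\in\ell^2G$ and $z\in\mathcal B$, the element $\sum_{s,t}\overline{\xi(s)}z(s,t)\zeta(t)$ of $\mathcal A$ has Lipschitz seminorm at most $1$. Thus $\|z^\phi-z^{\phi'}\|\le\rho(\phi,\phi')$ for all states $\phi,\phi'$. The claim follows for all states, and by linearity for all $\phi$.

Finally, write $\Psi=\sum_{i=1}^r\phi_i(\cdot)y_i$ in (8.1), with $\phi_i\in A^*$. Applying (8.1) to all finite corners of $z$ gives
$$\|z\|\le\varepsilon\|[1\otimes D_{\mathcal A},z]\|+\sum_i\|y_i\|\,\|z^{\phi_i}\|.$$
Apply this to differences of elements of $\mathcal B$ and use the claim. ∎

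## 9. The lamplighter group

*Proof of Theorem D.* Write an element of $(\mathbb Z/2)\wr\mathbb Z$ as a position $p\in\mathbb Z$ together with a finite set of lit edges of the line. Take the four generators "step left or right, optionally switching the edge traversed".

Let $[l,r]$ be the smallest interval containing $0$, $p$ and all lit edges. The word length is the length of a shortest walk from $0$ to $p$ covering $[l,r]$, namely
$$\ell_1=2(r-l)-|p|.$$
The group acts on the product of the two trivalent trees of its Diestel–Leader model [Wo], with finite vertex stabilizers. The two tree distances are $2r-p$ and $p-2l$. So the associated length is
$$\ell_2=2(r-l),$$
which is proper.

Let $E_k\in\mathbb CG$ be the averaging projection of the subgroup of lamps in $[0,k]$. We use the representation of Section 2. In it, $E_k$ is a direct sum of rank-one projections. Each averages over the $k$ lamps in $[p,p+k]$, with all other data fixed.

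The commutator of such a projection with a real diagonal matrix has norm equal to the standard deviation of the diagonal entries. (This fact is used in a similar way for free groups in [AK].)

On one block, $p$ and $l$ are constant. We have $r=\max(r_0,p+k-Z)$, where $r_0$ is constant and $Z$ counts the consecutive unlit lamps at the right end of $[p,p+k]$. Since $\mathbb P(Z\ge i)\le2^{-i}$,
$$\operatorname{Var}(r)\le\mathbb EZ^2\le\sum_{i\ge1}(2i-1)2^{-i}=3 .$$
Therefore $L_{\ell_1}(E_k)=L_{\ell_2}(E_k)\le2\sqrt3$ for all $k$.

However, $\|E_k-E_{k'}\|=1$ for $k\ne k'$, and $\tau(E_k)=2^{-k}\to0$. So the set (1.1) is not totally bounded for either length. ∎
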